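\documentclass[11pt]{article}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,fullpage,hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Counting Solid and Higher-Dimensional Partitions\\ with Boltzmann Samplers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

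\begin{abstract}
The number $p_d(n)$ of $d$-dimensional partitions of $n$ is well understood for ordinary and plane partitions, whose generating functions factor. For $d\ge3$, the logarithm of $p_d(n)$ is known to have order $n^{d/(d+1)}$, but it has been an open problem whether the ratio converges. We prove that it converges in every dimension, with a power-saving error term, and that a uniformly random partition has a limit shape. We also show that the limiting constants tend to $e\log 2$ as $d\to\infty$. The proofs use a Boltzmann sampler for small patches of a partition, with one parameter for each lattice edge. We tune the parameters to a prescribed slope and bound the rejection rate with correlation inequalities, so that no product formula is needed.
\end{abstract}

\section{Introduction}
A \emph{$d$-dimensional partition} is a stable pile of unit cubes in the corner of a $(d+1)$-dimensional room. The cases $d=1,2,3$ are called integer partitions, plane partitions, and \emph{solid partitions}. In statistical physics these piles model the corner of a melting crystal, and in algebra they index monomial ideals of finite colength. Let $p_d(n)$ be the number of piles with $n$ cubes. Hardy and Ramanujan~\cite{HR18} and Wright~\cite{Wri31} used the product formulas of Euler and MacMahon to obtain asymptotic formulas, which give
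\begin{equation}\label{eq:classical}
 \log p_1(n)\sim 2\,\zeta(2)^{1/2}n^{1/2},\qquad
 \log p_2(n)\sim 3\,(\zeta(3)/4)^{1/3}n^{2/3}.
\end{equation}
In both cases a random pile has an explicit limit shape~\cite{Ver96,CK01,OR03}.

No formula for the generating function is known when $d\ge3$. Bhatia, Prasad, and Arora~\cite{BPA97} proved that $n^{-d/(d+1)}\log p_d(n)$ stays between two positive constants. Yeliussizov~\cite{Yel24} showed that its limit points lie between
\begin{equation}\label{eq:known}
 \frac{(d+1)\log 2}{((d+1)!)^{1/(d+1)}}
 \qquad\text{and}\qquad
 (d+1)\,\zeta(d+1)^{1/(d+1)},
\end{equation}
and Oganesyan~\cite{Oga24} bounded them by a large constant independent of $d$. Simulations that presuppose a limit for solid partitions have produced the estimates $1.79$~\cite{MR03} and, more recently, $1.822$~\cite{DG15}. To our knowledge, the existence of the limit and of a limit shape had not been proved for any $d\ge3$.

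\emph{Boltzmann samplers}~\cite{AT94,DFLS04} suggest a way to approach such questions. A hard constraint is replaced by an exponential weight, the weight is tuned so that the constraint holds in expectation, and unwanted outputs are rejected. Bernstein, Fahrbach, and Randall~\cite{BFR18} carried out this program for Bose--Einstein condensates and other weighted partitions, reading off the rejection rate from the rightmost pole of a Dirichlet series. A bound on the rejection rate also has enumerative content: if a sampler of high entropy is seldom rejected, then there are many acceptable objects.

In this paper we apply the scheme of tuning and rejection to small pieces of a $d$-dimensional partition. This settles both existence problems in every dimension.

\subsection{Higher-Dimensional Partitions}
Let $\N=\{0,1,2,\dots\}$. Formally, a $d$-dimensional partition is a finitely supported function $\pi:\N^d\to\N$ that is nonincreasing in each coordinate. Its size is $|\pi|=\sum_u\pi(u)$, which is also the volume of its \emph{diagram}
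\[
 K(\pi)=\{(x,t)\in(0,\infty)^d\times(0,\infty): t<\pi(\lfloor x\rfloor)\}.
\]
Up to boundaries, the set of diagrams is invariant under permutations of all $d+1$ coordinates.

For example, there are four solid partitions of $2$, since the second cube can be attached along any of four axes. For $n=1,\dots,6$ there are $1,4,10,26,59,140$. MacMahon conjectured that $p_d(n)$ counts weighted partitions with $\binom{k+d-2}{d-1}$ types of summands of size $k$. This predicts $141$ in place of $140$~\cite{ABMM67}. It was later conjectured that his formula still gives the correct growth constant~\cite{MR03,BGP12}, namely $\frac{d+1}{d}(d\,\zeta(d+1))^{1/(d+1)}$. The lower bound in~\eqref{eq:known} refutes this for $d\ge7$.

\subsection{Results}
In Section~\ref{sec:entropy} we define an open set $W_d\subset(0,\infty)^{d+1}$ whose complement in the orthant is convex and whose volume $V_d$ is finite and positive. It determines the growth of $p_d(n)$.

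\begin{restatable}{theorem}{countthm}\label{thm:count}
For every fixed $d\ge1$, the constant $\gamma_d=(d+1)V_d^{1/(d+1)}$ satisfies
\[
 \log p_d(n)=\gamma_d\,n^{d/(d+1)}+O\big(n^{(d-1/8)/(d+1)}\big).
\]
\end{restatable}

\noindent
In particular, there are $\exp(\gamma_3n^{3/4}+O(n^{23/32}))$ solid partitions of $n$. The set $W_d$ is also the limit shape, with an explicit large deviation bound.

\begin{restatable}{theorem}{shapethm}\label{thm:shape}
Fix $d\ge1$, let $\pi$ be a uniformly random $d$-dimensional partition of $n$, and let $N=(n/V_d)^{1/(d+1)}$. Uniformly for $0<\varepsilon\le1$,
\[
 \P\big(\vol(K(\pi)\,\triangle\,NW_d)\ge2\varepsilon n\big)
 \le\exp\Big(-\frac{d\,\gamma_d}{(d+1)^2}\,\varepsilon^2n^{d/(d+1)}
 +O\big(n^{(d-1/8)/(d+1)}\big)\Big).
\]
\end{restatable}

We do not obtain a closed form for $\gamma_d$ when $d\ge3$. However, the geometry of $W_d$ shows that the lower bound in~\eqref{eq:known} is asymptotically sharp in high dimensions.

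\begin{restatable}{theorem}{highthm}\label{thm:high}
As $d\to\infty$, we have $\gamma_d=e\log2+O(d^{-1/2}\log d)$. Moreover, $\gamma_3<2.233$, and $\gamma_d<2.7$ for every $d\ge1$.
\end{restatable}

\noindent
For comparison, the upper bound in~\eqref{eq:known} is about $4.08$ at $d=3$. MacMahon's constants tend to $1$, whereas $e\log2=1.884\ldots$.

\subsection{Techniques}
At an intermediate scale, a large partition consists of patches that each have an average slope. The entropies of the patches give an upper bound on $\log p_d(n)$. To match this bound we must join patches together, which is cheap only if they are nearly flat. A random patch of high entropy may be flat on average and yet never be close to flat.

We overcome this by tuning a Boltzmann sampler with a separate parameter on every edge of the patch. (Tuning many parameters by convex minimization appears in~\cite{BBD18}.) The tuned sampler has the largest entropy compatible with the slope. Its weights also satisfy the lattice condition of the four functions theorem, whatever the parameters are. We deduce that rejecting the patches that are not flat costs almost nothing. This step is similar in purpose to the local limit theorem in~\cite{BFR18}, which relies on independence. It adapts the martingale argument of Cohn, Elkies, and Propp~\cite{CEP96} and the log-concavity of height differences found in Sheffield's work~\cite{She05}. The Bose--Einstein generating function supplies the a priori bound with which we cut off the long arms of a diagram.

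Variational principles for height functions go back to Cohn, Kenyon, and Propp~\cite{CKP01}. The closest results in higher dimensions are those of Sheffield~\cite{She05}, Lammers~\cite{Lam21}, and Lammers and Tassy~\cite{LT24}. They are qualitative large deviation principles on bounded domains, and our proofs do not use them. The description of a limit shape by a Legendre transform is the Wulff construction, applied to partitions with $d\le2$ in~\cite{Shl01,CK01}. Our estimate for large $d$ is in the spirit of the entropy approach to Dedekind's problem~\cite{Pip99,Kah02}. Falgas-Ravry, R\"aty, and Tomon~\cite{FRT23} proved an analogous high-dimensional estimate for partitions in a cube with no constraint on their size.

\section{Preliminaries}
We first record two facts about the Boltzmann distribution on partitions. We then state the correlation inequality that we need and define the limit shape.

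Write $D=d+1$, $\one=(1,\dots,1)$, $|x|=\sum_ix_i$ for a nonnegative vector $x$, and $B_\ell=\{0,\dots,\ell-1\}^d$. Inequalities between vectors are coordinatewise, and logarithms are natural. Implied constants may depend on $d$, except in statements about $d\to\infty$. The notation $\tO$ also hides powers of $\log N$.

We use $H$ for Shannon entropy. An $\N$-valued variable with mean at most $t$ has entropy at most
\[
 h(t)=(1+t)\log(1+t)-t\log t,
\]
with equality for the geometric distribution of mean $t$. The function $h$ is increasing and concave, and $h(t)\le2\sqrt t$ because $\log(1+x)\le\sqrt x$.

\subsection{Boltzmann Sampling}
\begin{definition}
The \emph{Boltzmann distribution} with parameter $\delta>0$ gives the partition $\pi$ probability $e^{-\delta|\pi|}/Z(\delta)$, where $Z(\delta)=\sum_np_d(n)e^{-\delta n}$.
\end{definition}

The \emph{drop} of a function $f$ along the edge $(u,i)$ is $X_{u,i}(f)=f(u)-f(u+e_i)$. For a partition, summation by parts gives
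\begin{equation}\label{eq:parts}
 \sum_{u\in\N^d}(u_i+1)X_{u,i}(\pi)=|\pi|\qquad(1\le i\le d).
\end{equation}
When $d=1$ the drops are the multiplicities of the parts, and they are independent under the Boltzmann distribution. In general they are dependent, but a partition can still be encoded as a configuration of bosons. The following argument is essentially Yeliussizov's~\cite{Yel24}.

\begin{lemma}\label{lem:bose}
For all $\delta>0$, we have $\log Z(\delta)\le\zeta(d+1)(d/\delta)^d$.
\end{lemma}
\begin{proof}
Place $a(u)=\min_iX_{u,i}(\pi)$ bosons in a state $u$ of energy $|u|+d$. Since $\pi(u)=a(u)+\max_i\pi(u+e_i)$ and $\pi$ has finite support, $a$ determines $\pi$. The total energy is at most $d|\pi|$ by~\eqref{eq:parts}. With $\beta=\delta/d$, it follows that
\[
 \log Z(\delta)\le-\sum_{u\in\N^d}\log\big(1-e^{-\beta(|u|+d)}\big)
 =\sum_{j\ge1}\frac{1}{j(e^{j\beta}-1)^d}\le\zeta(d+1)\beta^{-d}.\qedhere
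\]
\end{proof}

\noindent
These boson configurations are weighted partitions with $\binom{k-1}{d-1}$ types of summands of size $k$. The bound is the contribution of the rightmost pole, at $d$, of their Dirichlet series.

\begin{lemma}\label{lem:box}
There is a constant $C$ such that, if $\delta\le1/2$ and $M\ge C\delta^{-1}\log\delta^{-1}$ is an integer, then $K(\pi)\subseteq[0,M]^D$ with Boltzmann probability at least $1/2$.
\end{lemma}
\begin{proof}
Let $S_j=\{u:\pi(u)>j\}$ and $T_j=\sum_u(\pi(u)-j)_+$, so that $\#S_j=T_j-T_{j+1}$. Given $S_0,\dots,S_j$, the function $\rho=(\pi-j-1)_+$ is an arbitrary partition supported in $S_j$, with probability proportional to $e^{-\delta|\rho|}$. The map $\rho\mapsto\lfloor\rho/2\rfloor$ is at most $2^{\#S_j}$-to-one on these partitions, so
\[
 \sum_\rho e^{-\delta|\rho|/2}\le2^{\#S_j}\sum_\rho e^{-\delta|\rho|}.
\]
That is, $\E[e^{\delta T_{j+1}/2}\mid S_0,\dots,S_j]\le2^{\#S_j}$. Jensen's inequality gives $\frac\delta2\E T_{j+1}\le\E T_j-\E T_{j+1}$. It also gives $\frac\delta2\E T_0\le\log(Z(\delta/2)/Z(\delta))$, which is $O(\delta^{-d})$ by Lemma~\ref{lem:bose}. Therefore
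\[
 \P(\pi(0)>M)\le\E T_M=O\big((1+\delta/2)^{-M}\delta^{-D}\big),
\]
and this is at most $1/(2D)$ for large $C$. By symmetry, the same bound holds along each of the $D$ axes.
\end{proof}

\subsection{Correlation Inequalities}
For families $\cA,\cB$ of integer-valued functions, let $\cA\vee\cB$ and $\cA\wedge\cB$ be the families of pointwise maxima $f\vee g$ and minima $f\wedge g$ with $f\in\cA$ and $g\in\cB$. We use a special case of the four functions theorem.

\begin{theorem}[\cite{AD78}]\label{thm:ad}
Let $\omega\ge0$ be a weight on a countable distributive lattice such that $\omega(f)\omega(g)\le\omega(f\vee g)\omega(f\wedge g)$ for all $f,g$. Then the total weights of any two families satisfy
\[
 \omega(\cA)\,\omega(\cB)\le\omega(\cA\vee\cB)\,\omega(\cA\wedge\cB).
\]
\end{theorem}

\noindent
The countable case follows from the finite one because finite subfamilies generate finite sublattices.

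An integer-valued variable is \emph{log-concave} if its mass function satisfies $p(a)p(b+1)\le p(a+1)p(b)$ whenever $a\le b$. It is standard that its tail $k\mapsto\P(Y\ge k)$ is then log-concave too.

\begin{lemma}\label{lem:tail}
If $Y$ is log-concave, $r\ge1$, and $\P(|Y-a|\ge r)\le1/4$, then $\P(|Y-a|\ge4jr)\le2\cdot3^{-j}$ for all integers $j\ge1$.
\end{lemma}
\begin{proof}
The tail falls by a factor of at least $3$ between $\lfloor a-r\rfloor$ and $\lceil a+r\rceil$, an interval of length at most $4r$. By log-concavity it does so on every later interval of the same length. The same argument applies to $-Y$.
\end{proof}

\subsection{Surface Entropy}\label{sec:entropy}
Let $E_\ell$ be the set of edges $(u,i)$ with $u\in B_\ell$ and $1\le i\le d$, and let $C_\ell$ be the set of their endpoints. Exactly $d\ell^{d-1}$ of these edges leave $B_\ell$.

\begin{definition}
A \emph{patch} is a function $f:C_\ell\to\Z$ with $f(0)=0$ and $X_e(f)\ge0$ for all $e\in E_\ell$. A random patch is \emph{$s$-admissible}, for a slope $s\in[0,\infty)^d$, if $\E X_{u,i}(f)\le s_i$ for all $(u,i)\in E_\ell$. Let
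\[
 \sigma_\ell(s)=\ell^{-d}\sup\{H(f): f\text{ is $s$-admissible}\}.
\]
\end{definition}

A patch is determined by its drops, so $0\le\sigma_\ell(s)\le\sum_ih(s_i)$. The function $\sigma_\ell$ is nondecreasing, and it is concave because entropy is concave under mixing. Since $E_{2\ell}$ is a disjoint union of $2^d$ translates of $E_\ell$, subadditivity of entropy gives $\sigma_{2\ell}\le\sigma_\ell$. From now on, $\ell\ge2$ is always a power of two.

\begin{definition}
The \emph{surface entropy} is $\sigma=\lim_{j\to\infty}\sigma_{2^j}$. For $y\in(0,\infty)^d$ let
\[
 F(y)=\sup_{s\ge0}\,(\sigma(s)-y\cdot s).
\]
The \emph{limit shape} is $W_d=\{(y,t):y>0,\ 0<t<F(y)\}$, and its volume is $V_d=\int F(y)\,dy$.
\end{definition}

We write $\sigma^{(d)}$ and $F_d$ when the dimension varies. The function $F$ is nonnegative, convex, and nonincreasing. At any $s>0$ the concave nondecreasing function $\sigma$ has a supergradient $y_0\ge0$. Taking $y=y_0+\epsilon\one$ with $\epsilon\to0$ shows that
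\begin{equation}\label{eq:dual}
 \sigma(s)=\inf_{y>0}\,(F(y)+y\cdot s)\qquad(s>0).
\end{equation}

\begin{lemma}\label{lem:slice}
If $d\ge2$ and a prime denotes deletion of the $j$th coordinate, then $\sigma^{(d)}(s)\le\sigma^{(d-1)}(s')$ and $F_d(y)\le F_{d-1}(y')$. For all $d\ge1$,
\[
 F(y)\le-\log\big(1-e^{-\max_iy_i}\big)
 \qquad\text{and}\qquad
 \frac{(\log2)^D}{D!}\le V_d<\infty.
\]
\end{lemma}
\begin{proof}
Cut a patch into the $\ell$ slices $u_j=0,\dots,\ell-1$. After subtracting a constant, each slice is a $(d-1)$-dimensional patch. To recover the whole patch we also need $\ell-1$ drops along the $j$th axis and the $\ell^{d-1}$ drops that leave $B_\ell$ in direction $j$. These have entropy $o(\ell^d)$ for fixed $s$. This proves the inequality for $\sigma$, and the one for $F$ follows.

We have $\sigma^{(1)}=h$, so $F_1(y)=-\log(1-e^{-y})$. Deleting all but the largest coordinate of $y$ gives the stated bound on $F$, which is integrable.

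Finally, if $\beta_u$ are independent fair bits, then $f(u)=\beta_u-\beta_0-|u|$ is $\one$-admissible. Hence $\sigma(\one)\ge\log2$ and $F(y)\ge\log2-|y|$, so $W_d$ contains the simplex $\{x>0:|x|<\log2\}$.
\end{proof}

\section{Counting Higher-Dimensional Partitions}
Our main tool is Algorithm~\ref{alg:patch}, which produces a nearly affine function with a given slope $s>0$. We use it only for counting and make no claim about its running time. For parameters $z=(z_e)\in[0,\infty)^{E_\ell}$, let
\[
 \Xi(z)=\sum_{\text{patches }f}\exp\Big(-\sum_ez_eX_e(f)\Big).
\]
When this sum is finite, normalizing its terms gives a Boltzmann distribution $\P_z$ on patches. For an edge $e=(u,i)$ write $s_e=s_i$. The tolerance of the sampler is
\[
 \tau_\ell(s)=C_0(1+|s|)\sqrt\ell\,\log\ell,
\]
where $C_0$ is a sufficiently large constant depending only on $d$.

\begin{algorithm}[H]
\caption{Boltzmann sampler for flat patches.}\label{alg:patch}
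\begin{algorithmic}[1]
\Procedure{FlatPatch}{$\ell,s$}
 \State $z\gets$ a fixed minimizer of $\Psi(z)=\log\Xi(z)+\sum_ez_es_e$ on $[0,\infty)^{E_\ell}$
 \State $\mu(v)\gets\E_zf(v)$ for each $v\in B_\ell$
 \Repeat
  \State draw $f$ from $\P_z$
 \Until{$|f(v)-\mu(v)|\le\tau_\ell(s)$ for all $v\in B_\ell$}
 \State \textbf{return} the function $v\mapsto f(v)+\lfloor-s\cdot v-\mu(v)\rfloor$ on $B_\ell$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Tuning the Boltzmann Sampler}
The first step is to check that the tuning is possible and loses no entropy.

\begin{lemma}\label{lem:tune}
For $s>0$, the function $\Psi$ has a minimizer $z$ with $\Xi(z)<\infty$. A patch drawn from $\P_z$ is $s$-admissible and has entropy $\ell^d\sigma_\ell(s)$.
\end{lemma}
\begin{proof}
The function $\Psi$ is finite when all $z_e>0$, and it is lower semicontinuous by Fatou's lemma. It tends to infinity with $|z|$ because $\Xi\ge1$. Thus it attains a finite minimum at some $z$. Its right derivative in $z_e$ is $s_e-\E_zX_e$ by monotone convergence. This is nonnegative at the minimum, which proves admissibility.

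The map $f\mapsto\lfloor f/2\rfloor$ on patches is at most $2^{\#C_\ell}$-to-one, and $X_e(\lfloor f/2\rfloor)\le(X_e(f)+1)/2$. Hence $\Xi(z/2)<\infty$, so $t\mapsto\Psi(tz)$ is differentiable at $t=1$. Its derivative vanishes there, which means that $\sum_ez_e\E_zX_e=\sum_ez_es_e$. The entropy of $\P_z$ is therefore $\Psi(z)$. By Gibbs' inequality, every $s$-admissible patch satisfies
\[
 H(f)\le\log\Xi(z)+\sum_ez_e\E X_e(f)\le\Psi(z).\qedhere
\]
\end{proof}

\subsection{Rejection Rate of Algorithm~\ref{alg:patch}}
We know very little about the tuned parameters, so we rely on properties that hold for every $z$ with $\Xi(z)<\infty$. For an arbitrary function $f:C_\ell\to\Z$, let $\omega(f)=\exp(-\sum_ez_eX_e(f))$ if all drops are nonnegative, and let $\omega(f)=0$ otherwise. This weight is invariant under adding constants to $f$. It satisfies the hypothesis of Theorem~\ref{thm:ad}, because the exponent is linear in $f$ and nonnegativity of the drops is preserved by $\vee$ and $\wedge$.

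\begin{lemma}\label{lem:lattice}
Under the tuned distribution $\P_z$, every difference $f(u)-f(v)$ is log-concave. Moreover, let $0\in U\subseteq C_\ell$, and let $\xi,\xi'$ be values of $f|_U$ that have positive probability and satisfy $\xi\le\xi'\le\xi+k$ for an integer $k$. Then, for every $v$,
\[
 0\le\E_z[f(v)\mid f|_U=\xi']-\E_z[f(v)\mid f|_U=\xi]\le k.
\]
\end{lemma}
\begin{proof}
Let $p$ be the mass function of $f(u)-f(v)$. For each integer $c$, the family $\{f(v)=c,\ f(u)=c+a\}$ has weight $\Xi(z)p(a)$. For $a\le b$, Theorem~\ref{thm:ad} applied to $\{f(v)=0,\ f(u)=a\}$ and $\{f(v)=-1,\ f(u)=b\}$ gives $p(a)p(b+1)\le p(b)p(a+1)$.

The same theorem gives
\[
 \omega(f|_U=\xi,\ f(v)\ge t)\;\omega(f|_U=\xi')
 \le\omega(f|_U=\xi',\ f(v)\ge t)\;\omega(f|_U=\xi).
\]
Thus $f(v)$ is stochastically larger under $\xi'$ than under $\xi$. Likewise it is stochastically larger under the normalized weight on $\{f|_U=\xi+k\}$ than under $\xi'$. That weight is the conditional law under $\xi$ shifted by $k$.
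\end{proof}

\begin{lemma}\label{lem:reject}
Each trial of Algorithm~\ref{alg:patch} is rejected with probability at most $\ell^{-2}$.
\end{lemma}
\begin{proof}
Every drop is nonnegative and log-concave, with mean at most $|s|$. Markov's inequality and Lemma~\ref{lem:tail} give $\E X_e^2=O((1+|s|)^2)$.

Fix $v\in B_\ell$ and an increasing lattice path from $0$ to $v$. Let $Y_1,\dots,Y_k$ be the drops along it, where $k\le d\ell$. The martingale $M_j=\E[f(v)\mid Y_1,\dots,Y_j]$ ends at $f(v)$. With the earlier drops fixed, $M_j$ is a $1$-Lipschitz function of $Y_j$ by Lemma~\ref{lem:lattice}. Hence
\[
 \Var f(v)=\sum_{j=1}^k\E(M_j-M_{j-1})^2
 \le\sum_{j=1}^k\E\Var(Y_j\mid Y_1,\dots,Y_{j-1})
 =O\big(\ell(1+|s|)^2\big).
\]
The variable $f(v)=f(v)-f(0)$ is also log-concave. By Chebyshev's inequality, Lemma~\ref{lem:tail} applies to it with $a=\mu(v)$ and $r=O((1+|s|)\sqrt\ell)$. Taking $j=\lceil(d+3)\log\ell\rceil$ there gives
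\[
 \P_z\big(|f(v)-\mu(v)|>\tau_\ell(s)\big)\le2\ell^{-d-3}
\]
for large $C_0$. A union bound over $v$ finishes the proof.
\end{proof}

We can now convert the rejection rate into a count. Let $\cF_\ell(s)$ be the set of possible outputs of Algorithm~\ref{alg:patch}.

\begin{lemma}\label{lem:flat}
Every $g\in\cF_\ell(s)$ is nonincreasing and satisfies $g(0)=0$ and $|g(v)+s\cdot v|\le\tau_\ell(s)+1$ on $B_\ell$. Furthermore,
\[
 \log\#\cF_\ell(s)\ge\ell^d\sigma_\ell(s)-O\big(\ell^{d-1}(1+|s|)\big).
\]
\end{lemma}
\begin{proof}
The function $-s\cdot v-\mu(v)$ vanishes at $0$ and has drops $s_e-\E_zX_e\ge0$. Its floor is therefore nonincreasing, and the first assertion follows.

Draw $f$ from $\P_z$, and let $p\le\ell^{-2}$ be the rejection probability. We describe $f$ by the drops leaving $B_\ell$, the outcome of the test, and $f|_{B_\ell}$. On acceptance, the last of these takes at most $\#\cF_\ell(s)$ values. On rejection, each drop has conditional mean at most $|s|/p$. By Lemma~\ref{lem:tune},
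\[
 \ell^d\sigma_\ell(s)\le d\ell^{d-1}h(|s|)+\log2+\log\#\cF_\ell(s)+d\ell^d\,p\,h(|s|/p).
\]
The result follows because $p\,h(|s|/p)\le2\sqrt{p|s|}\le(1+|s|)/\ell$.
\end{proof}

\subsection{Assembling the Patches}
Flat patches can be joined by inserting a small step between neighbors. Let $G:B_{m\ell}\to\R$ be a nonincreasing target function, and assign a slope $s^b>0$ to each block $\ell b+B_\ell$ with $b\in B_m$. Suppose that an integer $T$ satisfies
\begin{equation}\label{eq:step}
 |G(\ell b+u)-G(\ell b)+s^b\cdot u|+\tau_\ell(s^b)+2\le T/2
 \qquad(b\in B_m,\ u\in B_\ell).
\end{equation}
For any choice of $g_b\in\cF_\ell(s^b)$, define
\begin{equation}\label{eq:glue}
 \pi(\ell b+u)=\lfloor G(\ell b)\rfloor+g_b(u)+T(dm-|b|).
\end{equation}
By Lemma~\ref{lem:flat}, the sum of the first two terms is within $T/2$ of $G(\ell b+u)$. The last term falls by $T$ from each block to the next. Hence $\pi$ is nonincreasing on $B_{m\ell}$. Its drops within a block determine the corresponding $g_b$.

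We first use this construction to bound the speed at which $\sigma_\ell$ converges.

\begin{lemma}\label{lem:rate}
For all $s\ge0$ and $y>0$,
\[
 \sigma_\ell(s)\le F(y)+y\cdot s+O\big((1+|s|)(1+|y|)\,\ell^{-1/2}\log\ell\big).
\]
\end{lemma}
\begin{proof}
Since $\sigma_\ell$ is nondecreasing, it suffices to treat $s>0$. Let $k$ be a power of two. Apply~\eqref{eq:glue} with $m=k+1$, $G(u)=-s\cdot u$, $s^b=s$, and $T=\lceil2\tau_\ell(s)+4\rceil$, choosing the $g_b$ independently and uniformly. For an independent uniform $\theta\in B_\ell$, consider the patch $f(u)=\pi(\theta+u)-\pi(\theta)$ on $C_{k\ell}$.

Any $\ell$ consecutive drops of $\pi$ in direction $i$ sum to at most $\ell s_i+2T$. Averaging over $\theta_i$ shows that $f$ is $(s+2T\ell^{-1}\one)$-admissible. Given $\theta$, it determines $g_b$ for all $b\in\{1,\dots,k-1\}^d$, so $H(f)\ge(k-1)^d\log\#\cF_\ell(s)$. Letting $k\to\infty$ gives
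\[
 \ell^{-d}\log\#\cF_\ell(s)\le\sigma(s+2T\ell^{-1}\one)\le F(y)+y\cdot s+2T|y|/\ell.
\]
Now apply Lemma~\ref{lem:flat}.
\end{proof}

Applying this estimate to the windows of a random partition gives the upper bound.

\begin{lemma}\label{lem:upper}
As $N\to\infty$, we have $\log Z(d/N)\le V_dN^d+\tO(N^{d-1/4})$.
\end{lemma}
\begin{proof}
Choose powers of two $\ell=\Theta(N^{1/2})$ and $L=\Theta(N^{3/4})$. Let $M=\Theta(N\log N)$ be a multiple of $L$ that is large enough for Lemma~\ref{lem:box} with $\delta=d/N$. Draw $\pi$ from the Boltzmann distribution conditioned on $K(\pi)\subseteq[0,M]^D$. Then
\begin{equation}\label{eq:gibbs}
 \log Z(d/N)\le\log2+H(\pi)-\frac dN\,\E|\pi|.
\end{equation}
Write $x_{u,i}=\E X_{u,i}(\pi)$. The drops along any line sum to at most $M$, so $\sum_{u,i}x_{u,i}\le dM^d$.

Given an offset $\phi\in B_L$, call $u$ a \emph{seam site} if $(u_j-\phi_j)\bmod L<\ell$ for some $j$. Each site is a seam site for at most a fraction $d\ell/L$ of the offsets. We can therefore fix $\phi$ so that the seam sites contribute $O(M^d\ell/L)$ to $\sum_{u,i}x_{u,i}$. For $b\in B_{M/L}$, set
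\[
 Q_b=\phi+Lb+B_L,\qquad
 s^b_i=L^{-d}\sum_{u\in Q_b+B_\ell}x_{u,i},\qquad
 y^b=\frac LN(b+\one).
\]
A seam site lies in at most $2^d$ of the sets $Q_b+B_\ell$, and any other site lies in at most one. In particular, $\sum_bL^d(1+|s^b|)=O(M^d)$.

Let $\pi^v$ be the patch $u\mapsto\pi(v+u)-\pi(v)$ on $C_\ell$, and fix $\theta\in B_\ell$. The patches $\pi^v$ with $v\in\bigcup_bQ_b$ and $v\equiv\phi+\theta\pmod\ell$ record all nonzero drops of $\pi$, except possibly at sites of $B_M$ with a coordinate below $2L$. There are $O(LM^{d-1})$ exceptional drops, each with at most $M+1$ values. Subadditivity and averaging over $\theta$ give
\[
 H(\pi)\le\ell^{-d}\sum_b\sum_{v\in Q_b}H(\pi^v)+\tO(LN^{d-1}).
\]
For uniform $v\in Q_b$ the patch $\pi^v$ is $s^b$-admissible. By concavity of entropy, the inner sum is at most $L^d\ell^d\sigma_\ell(s^b)$. Since $|y^b|=O(\log N)$, Lemma~\ref{lem:rate} yields
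\[
 H(\pi)\le\sum_bL^dF(y^b)+\sum_bL^d\,y^b\cdot s^b+\tO(N^{d-1/4}).
\]
The first sum is at most $V_dN^d$ because $F$ is nonincreasing. For $u\in Q_b+B_\ell$ we have $y^b_i\le(u_i+L)/N$. Hence, by~\eqref{eq:parts}, the second sum is at most
\[
 \sum_{u,i}\frac{u_i+L}{N}\,x_{u,i}+\tO(N^d\ell/L)
 \le\frac dN\,\E|\pi|+\tO(N^{d-1/4}).
\]
Substituting into~\eqref{eq:gibbs} completes the proof.
\end{proof}

For the lower bound we lay patches along a smoothed copy of the graph of $F$.

\begin{lemma}\label{lem:lower}
For every sufficiently large real $N$ there is a family $\cA_N$ of partitions with
\[
 \log\#\cA_N\ge DV_dN^d-\tO(N^{d-1/7}),
\]
all of whose members satisfy $\vol(K(\pi)\,\triangle\,NW_d)=\tO(N^{D-1/7})$.
\end{lemma}
\begin{proof}
Let $\eta=N^{-1/7}$ and choose a power of two $\ell=\Theta(\eta^{-4})$. Put $m=\lceil(2N\log N)/\ell\rceil$ and $R=m\ell/N$. Fix a smooth probability density $\psi$ supported in $[1,2]^d$, and for $y\ge0$ let
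\[
 \Phi(y)=\int F(y+\eta x)\psi(x)\,dx.
\]
This function is smooth, convex, and nonincreasing, and $0\le\Phi\le F$ on the open orthant. By Lemma~\ref{lem:slice}, $F=O(\log N)$ on $[\eta,\infty)^d$. Differentiating the kernel shows that the first and second derivatives of $\Phi$ are $\tO(\eta^{-1})$ and $\tO(\eta^{-2})$, respectively. The same lemma gives
\begin{equation}\label{eq:smooth}
 \int(F-\Phi)\le\int_{\min_iy_i\le2\eta}F=\tO(\eta),
 \qquad
 \int_{\max_iy_i\ge R}F=\tO(N^{-2}).
\end{equation}

Let $J(y)=\Phi(y)-y\cdot\nabla\Phi(y)$. For $b\in B_m$, let $y^b$ maximize $J$ on the cube $\frac\ell N(b+[0,1]^d)$, and take $s^b=\eta\one-\nabla\Phi(y^b)$. For every $y>0$, convexity gives
\[
 F(y)+y\cdot s^b\ge\Phi(y)-y\cdot\nabla\Phi(y^b)\ge J(y^b).
\]
It follows from~\eqref{eq:dual} that $\sigma_\ell(s^b)\ge\sigma(s^b)\ge J(y^b)$.

Take the target $G(x)=N\Phi(x/N)$. We have $|s^b|=\tO(\eta^{-1})$, so $\tau_\ell(s^b)=\tO(\eta\ell)$. By Taylor's theorem, the first term in~\eqref{eq:step} is $\tO(\eta\ell+\eta^{-2}\ell^2/N)=\tO(\eta\ell)$. Thus~\eqref{eq:step} holds with $T=\tO(\eta\ell)$. Let $\cA_N$ consist of all the functions~\eqref{eq:glue}, extended by zero outside $B_{m\ell}$. On $B_{m\ell}$ they satisfy
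\[
 0\le G\le\pi\le G+T(dm+1)=G+\tO(\eta N),
\]
so they are partitions. Together with~\eqref{eq:smooth} and the bound on $\nabla\Phi$, this also gives
\[
 \vol(K(\pi)\,\triangle\,NW_d)=\int\big|\pi(\lfloor x\rfloor)-NF(x/N)\big|\,dx=\tO(\eta N^D).
\]

By Lemma~\ref{lem:flat} and the choice of $y^b$,
\[
 \log\#\cA_N\ge\sum_b\ell^dJ(y^b)-\tO(\eta N^d)\ge N^d\int_{[0,R]^d}J-\tO(\eta N^d).
\]
Integration by parts shows that the last integral equals $D\int_{[0,R]^d}\Phi-O(R^de^{-R})$. This is $DV_d-\tO(\eta)$ by~\eqref{eq:smooth}.
\end{proof}

\subsection{Proving the Main Theorems}
We now combine the two bounds. Observe that $n=V_dN^D$ implies $DV_dN^d=\gamma_dn^{d/D}$.

\countthm*

\begin{proof}
Let $N=(n/V_d)^{1/D}$. By Lemma~\ref{lem:upper},
\begin{equation}\label{eq:cumulative}
 \log\sum_{j\le n}p_d(j)\le\frac{dn}{N}+\log Z(d/N)\le DV_dN^d+\tO(N^{d-1/4}).
\end{equation}
For the lower bound, apply Lemma~\ref{lem:lower} with $N'=N(1-N^{-1/8})$. If $n$ is large, every member of $\cA_{N'}$ has size at most $n$. Increasing $\pi(0)$ turns it into a partition of exactly $n$, and this map is at most $(n+1)$-to-one. Therefore
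\[
 \log p_d(n)\ge\log\#\cA_{N'}-\log(n+1)\ge DV_dN^d-O(N^{d-1/8}).\qedhere
\]
\end{proof}

If many partitions of $n$ were far from $NW_d$, their unions and intersections with the members of $\cA_N$ would be too numerous. This gives the limit shape without requiring strict concavity of $\sigma$.

\shapethm*

\begin{proof}
For an integer $0\le k\le n$, let $\cB_k$ be the set of partitions of $n$ with $k\le\vol(K(\pi)\setminus NW_d)<k+1$. By Lemma~\ref{lem:lower}, there is $n'\ge n$ with $n'=n(1+\tO(N^{-1/7}))$ such that, for every $k$, the members of $\cA_N\vee\cB_k$ have size at most $n'+k$ and those of $\cA_N\wedge\cB_k$ have size at most $n'-k$. Put $\alpha=d/D$. Theorem~\ref{thm:ad} with $\omega=1$ and~\eqref{eq:cumulative} give
\[
 \log\#\cA_N+\log\#\cB_k\le\gamma_d\big((n'+k)^\alpha+(n'-k)^\alpha\big)+O(N^{d-1/8}).
\]
The binomial series shows that $(1+x)^\alpha+(1-x)^\alpha\le2-\alpha(1-\alpha)x^2$ for $0\le x\le1$. Using the lower bound on $\#\cA_N$, we obtain
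\[
 \log\#\cB_k\le\gamma_dn^\alpha\Big(1-\frac{d}{D^2}\cdot\frac{k^2}{n^2}\Big)+O(N^{d-1/8}).
\]
Both $K(\pi)$ and $NW_d$ have volume $n$, so the event in the theorem forces $\pi\in\cB_k$ for some $k\ge\lfloor\varepsilon n\rfloor$. Sum over these $k$, divide by $p_d(n)$, and use Theorem~\ref{thm:count}.
\end{proof}

To compare dimensions, let $t_d=\sigma^{(d)}(\one)$. This sequence is nonincreasing by Lemma~\ref{lem:slice}.

\begin{lemma}\label{lem:recursion}
For $c>0$, the point $c\one$ lies in $W_d$ if and only if $c<t_d/(d+1)$. For $d\ge2$,
\[
 V_d\le\frac{t_{d-1}}{d}\,V_{d-1}.
\]
\end{lemma}
\begin{proof}
The law of a uniform diagram is symmetric in all $D$ coordinates. By Theorem~\ref{thm:shape}, permuting the coordinates therefore changes $W_d$ by a null set. Two open, downward closed subsets of the orthant that agree almost everywhere are equal, so $W_d$ is symmetric.

By definition, a positive vector $(y,t)$ lies in $W_d$ exactly when
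\begin{equation}\label{eq:halfspace}
 y\cdot s+t<\sigma(s)\qquad\text{for some }s\ge0.
\end{equation}
Hence $c\one\in W_d$ exactly when $c<a_d$, where $a_d=\sup_s\sigma(s)/(1+|s|)\ge t_d/D$. If a positive vector $x$ is outside $W_d$, then so is $(|x|/D)\one$, because the complement is convex and symmetric. Thus $|y|+F(y)\ge Da_d$ for all $y>0$, and~\eqref{eq:dual} gives $t_d\ge Da_d$. This proves that $a_d=t_d/D$.

Suppose that $x=(y,t)>0$ and $x+c\one\in W_d$. Then $c<a_d$, and by~\eqref{eq:halfspace} there is an $s$ with
\[
 y\cdot s+t<\sigma(s)-c(1+|s|)\le(1-c/a_d)\,\sigma(s).
\]
Consequently $x\in(1-c/a_d)W_d$.

By symmetry, the part of $W_d$ where the first coordinate is the smallest has volume $V_d/D$. Call that coordinate $c$. By Lemma~\ref{lem:slice}, the other $d$ coordinates form a point $x+c\one$ of $W_{d-1}$, with $x>0$ outside a null set. Applying the previous paragraph to $W_{d-1}$ gives
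\[
 V_d\le D\int_0^{a_{d-1}}(1-c/a_{d-1})^d\,V_{d-1}\,dc=a_{d-1}V_{d-1}.\qedhere
\]
\end{proof}

The numerical bounds start from the known shape of a plane partition.

\begin{proposition}[\cite{CK01}]\label{prop:ck}
For $A,B,C>0$, let $r(A,B,C)$ be the mean of $\log|A+Be^{i\theta}+Ce^{i\phi}|$ over $\theta,\phi\in[0,2\pi]$. The diagram of a uniform plane partition, rescaled to volume $\zeta(3)/4$, converges in probability to the region under the surface $\{(r-\log A,\,r-\log B,\,r-\log C)\}$.
\end{proposition}

\highthm*

\begin{proof}
We have $V_2=\zeta(3)/4$ by~\eqref{eq:classical}, so $W_2$ is the region in Proposition~\ref{prop:ck}. Its boundary meets the diagonal where each coordinate equals $r(1,1,1)=0.32306\ldots$. Lemma~\ref{lem:recursion} gives $t_2<0.97$ and
\[
 \gamma_3\le4\,(0.32307\,\zeta(3)/4)^{1/4}<2.233.
\]
Iterating that lemma and using $D!\ge\sqrt{2\pi D}\,(D/e)^D$, we find for $d\ge2$ that
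\begin{equation}\label{eq:product}
 \gamma_d^D=D^DV_d\le\frac{D^D}{d!}\cdot\frac{\zeta(3)}2\prod_{j=2}^{d-1}t_j
 \le e^D\sqrt{\frac D{2\pi}}\cdot\frac{\zeta(3)}2\prod_{j=2}^{d-1}t_j.
\end{equation}
Since $t_j<0.97$, the right side is at most $(0.97e)^D\sqrt{0.07D}$. The inequality $x\le e^{x/e}$ then gives $\gamma_d\le0.97e^{1.013}<2.7$. Also $\gamma_1=\pi\sqrt{2/3}<2.7$.

Lemma~\ref{lem:high} below shows that $t_j\le\log2+O(j^{-1/2}\log j)$. The product in~\eqref{eq:product} is therefore at most $(\log2)^D\exp(O(\sqrt d\log d))$, which gives the asymptotic upper bound. The lower bound follows from $V_d\ge(\log2)^D/D!$ and Stirling's formula.
\end{proof}

\subsection{Surface Entropy in High Dimensions}
It remains to bound $t_d$. We reveal a patch on a sparse set of sites and show that this confines each other value to about two possibilities on average.

\begin{lemma}\label{lem:high}
Let $d\ge2$ and $k=\lfloor\sqrt{d-1}\rfloor$. Then
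\[
 t_d\le\log(2+1/k)+h(1/k)+h(1)/k.
\]
\end{lemma}
\begin{proof}
Let $f$ be a $\one$-admissible patch on $C_\ell$ with $\ell\ge4$. Independently of $f$, choose uniformly at random disjoint $k$-sets of directions $I_0,\dots,I_{k-1}$, a direction $i_*$ outside all of them, and a residue $c_0$ modulo $k$. Define
\[
 c(u)=c_0+\sum_{j=0}^{k-1}j\sum_{i\in I_j}u_i\pmod k,
 \qquad S=\{u\in B_\ell:c(u)=0\}.
\]
For $w\in B_{\ell-1}$, let $I(w)=I_j$ with $j\equiv-c(w)$. Then $w+e_i\in S$ for all $i\in I(w)$, so
\[
 q(w)=\max_{i\in I(w)}f(w+e_i)\le f(w)
\]
is determined by $f|_S$. Call the sites of $\{1,\dots,\ell-2\}^d$ \emph{interior}. For an interior site $v$, put $w=v-e_{i_*}$ and
\[
 Y_v=(f(v)-q(w))_+,\qquad \Delta_v=q(w)-q(v)+Y_v\ge0.
\]

First fix the random choices. The values of $f$ at noninterior sites have entropy $O(\ell^{d-1}\log\ell)$. Each interior site $u\in S$ has a neighbor $u-e_i\in S$ with $i\in I_0$, so the remaining values on $S$ cost at most $h(1)$ each. Given $f|_S$ and $Y_v$, the value $f(v)$ lies in the known interval $[q(v),q(v)+\Delta_v]$. Hence
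\begin{equation}\label{eq:reveal}
 H(f)\le O(\ell^{d-1}\log\ell)+h(1)\,\#S
 +\sum_{v\text{ interior}}\big(h(\E Y_v)+\log(1+\E\Delta_v)\big).
\end{equation}
Along a line of interior sites $v_1,\dots,v_{\ell-2}$ in direction $i_*$, preceded by $v_0$, the terms $q(w)-q(v)$ telescope. Their sum is at most $f(v_0)-f(v_{\ell-2}+e_i)$ for any $i\in I(v_{\ell-2})$, and this has mean at most $\ell-1$.

Now average over the random choices. The mean of $\#S$ is $\ell^d/k$. Fix $v$ and $i_*$. Since $c_0$ is uniform, $I(w)$ is a uniform $k$-set of directions other than $i_*$. Changing the summation variable from $v$ to $w$, we see that the mean of $\sum_vY_v$ is at most
\[
 \sum_{w\in B_{\ell-1}}\E\Big(\min_{i\in I}X_{w,i}-X_{w,i_*}\Big)_+,
\]
where $I$ is a uniform $k$-set and $i_*$ is a uniform direction outside it. Condition on $f$ and on $I\cup\{i_*\}$. A term is positive only if $i_*$ has the strictly smallest of these $k+1$ drops, which has probability at most $1/(k+1)$. In that case it is at most the sum of the $k+1$ drops divided by $k$. Every drop has mean at most $1$, so each expectation is at most $1/k$.

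Thus, as $\ell\to\infty$, the averages of $\E Y_v$ and $\E\Delta_v$ over the interior sites and the random choices are at most $1/k+o(1)$ and $1+1/k+o(1)$. Apply Jensen's inequality in~\eqref{eq:reveal}, divide by $\ell^d$, and let $\ell\to\infty$.
\end{proof}

\section{Conclusion}
We have proved that $d$-dimensional partitions have a growth constant and a limit shape for every $d$, and that the constants converge to $e\log2$. The central point is that a Boltzmann sampler with enough parameters maximizes entropy and is also concentrated. Tuning therefore turns a slope that holds only on average into a large supply of flat patches.

Several questions remain. We do not decide whether $\gamma_d$ differs from MacMahon's constant for $3\le d\le6$. For $d=3$, simulations~\cite{DG15} indicate that it is larger, and by Theorem~\ref{thm:count} this is equivalent to $V_3>\zeta(4)/27$. The exponent $1/8$ is not optimal for $d\le2$, and we do not know the true order of the second term for $d\ge3$. It would also be interesting to know whether a uniform solid partition of $n$ can be sampled in polynomial time.

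\end{document}
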